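\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,geometry,hyperref}
\allowdisplaybreaks[1]

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Dimension-free weighted estimates]{A dimension-free weighted estimate of the Riesz transforms and of the maximal function for classical Muckenhoupt weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vector Riesz transform and the centered maximal function have norm at most $C\,[w]_{A_2}\log^2(e[w]_{A_2})$ in $L^2(\R^n,w)$, where $C$ is an absolute constant and $[w]_{A_2}$ is the classical characteristic, taken over Euclidean balls. The same proof gives the linear bound $Cn^2[w]_{A_2}$. We obtain the corresponding estimates, with the optimal power of $[w]_{A_p}$, for all $1<p<\infty$ and for Riesz transforms of every order. The dyadic lattice is replaced by a random walk, and the doubling of the measure is replaced by its concentration.
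\end{abstract}

\maketitle

\section{Introduction}

We start from two known theorems about the centered maximal function $M$ over Euclidean balls and the vector Riesz transform $R=\nabla(-\Delta)^{-1/2}$ in $\R^n$. The first is due to Buckley \cite{Buck} for $M$, and to Petermichl \cite{Petm} for $R$ (with the extrapolation of \cite{DGPP} when $p\ne2$).

\begin{thm}\label{old1}
If $1<p<\infty$ and $w\in A_p$, then
$$
\|M\|_{L^p(w)}\le C(n,p)\,[w]_{A_p}^{1/(p-1)},\qquad
\|R\|_{L^p(w)}\le C(n,p)\,[w]_{A_p}^{\max\{1,1/(p-1)\}}.
$$
Neither exponent can be lowered, even for $n=1$.
\end{thm}

The second is due to Stein \cite{St}; see also \cite{StSt}.

\begin{thm}\label{old2}
If $1<p<\infty$, the norms of $M$ and $R$ in unweighted $L^p(\R^n)$ are bounded independently of $n$.
\end{thm}

Theorem \ref{old1} grew into the $A_2$ theorem of Hyt\"onen \cite{H} for all Calder\'on--Zygmund operators. Nazarov and Volberg \cite{NV} gave a short proof of its main ingredient, the weighted estimate of dyadic shifts, on any geometrically doubling metric space, and the $A_2$ theorem on such spaces followed in \cite{NRV}. The argument of \cite{NV} avoids the doubling constant of the weight, but it uses the doubling constant of the underlying measure throughout. That constant bounds the number of sons of a cube, the size of the Haar functions, and the ratio of averages over a son and its father. In $\R^n$ it equals $2^n$. So these methods do not recover Theorem \ref{old2} even for $w=1$, and one is led to ask whether the two theorems can hold together.

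The known answers either change the characteristic or restrict the weight. Petermichl and Volberg \cite{PV} estimated second order Riesz transforms by the characteristic built from heat extensions, with an argument that does not see the dimension. Domelevo, Petermichl and Wittwer \cite{DPW} proved that the norm of $R$ in $L^2(w)$ is at most an absolute constant times the characteristic built from Poisson extensions; see \cite{DPS} for other $p$ and for manifolds. But they also observed that for $n\ge2$ the Poisson class is smaller than $A_2$. For example, $w(x)=|x|$ has $[w]_{A_2}\le 8$ in every dimension $n\ge2$, while its Poisson extension is infinite. Other dimension-free inequalities for semigroup characteristics are in \cite{SZ}. For the maximal function with power weights and other radial weights see \cite{DV}, \cite{CS}. We know of no earlier dimension-free bound, for either operator, by any function of the classical characteristic alone.

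In this paper we prove such a bound, and it has the optimal power of the characteristic (Theorem \ref{main}). It differs from Theorem \ref{old1} by a logarithmic factor. We do not know whether this factor can be removed.

The proof has two ingredients. The first is geometric. In $\R^n$ two balls of radius $\sqrt n$ with centers at distance $1$ overlap substantially. We show that the logarithm of a (slightly softened) average of $w$ over such a ball is a Lipschitz function of the center, with constant about $\sqrt{\log(e[w]_{A_p})}$. By concentration of measure, such an average changes only by a bounded factor, on average, when the center is moved at random by a distance as large as $\sqrt n$ divided by this constant. This gives a random walk along which the martingale characteristic of $w$ is at most $C[w]_{A_p}$, and whose ratio of consecutive scales is controlled independently of $n$. Scales separated by a factor depending on $n$ have long been used for maximal functions, see \cite{StSt}, \cite{NT}.

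The second ingredient is a bilinear embedding along this walk, which takes the place of the estimate of shifts in \cite{NV}. Its form comes from \cite{PV}. Its proof adapts the stopping time argument for non-homogeneous martingales of Lacey \cite{La}; see also \cite{TTV}, \cite{DPS}, \cite{GL}. For the maximal function we use in addition the Mellin transform method of Cowling \cite{Cow}.

\section{Shifts of order $m,m'$}

Let $1<p<\infty$, let $w$ be a weight on $\R^n$, and let $\sigma=w^{-1/(p-1)}$. Put
$$
Q:=[w]_{A_p}:=\sup_B\av w_B\av\sigma_B^{p-1},\qquad
\ell:=\min\{n,\log(eQ)\},\qquad p_*:=\max\Big\{1,\frac1{p-1}\Big\},
$$
where $B$ runs over all Euclidean balls and $\av{\cdot}_B$ is the average over $B$. Note that $\ell\ge1$. We write $\nabla^m f$ for the tensor of all derivatives $\partial_{i_1}\cdots\partial_{i_m}f$, and $|\nabla^mf|$ for its Hilbert--Schmidt norm. The full Riesz transform of order $d\ge 1$ is $R^{(d)}=\nabla^d(-\Delta)^{-d/2}$, so that $R=R^{(1)}$.

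\begin{thm}\label{main}
For all $n\ge1$, $1<p<\infty$ and $w\in A_p(\R^n)$,
\begin{align}
\big\|\,|R^{(d)}f|\,\big\|_{L^p(w)}&\le C(p,d)\,\ell^{1+d/2}\log(e\ell)\;Q^{p_*}\,\|f\|_{L^p(w)},\label{mainR}\\
\|Mf\|_{L^p(w)}&\le C(p)\,\ell\log(e\ell)\;Q^{1/(p-1)}\,\|f\|_{L^p(w)}.\label{mainM}
\end{align}
The constants do not depend on $n$ or $w$. In particular, the norms of $R$ and $M$ in $L^2(w)$ are at most
$$
C\,[w]_{A_2}\min\{n^2,\ \log^2(e[w]_{A_2})\}
$$
with an absolute constant $C$.
\end{thm}

From now on $C,c$ are positive constants depending only on $p$ (and on $d$ in the proof of \eqref{mainR}). If $\mu$ is a measure, $\mu_r$ is its image under $z\mapsto rz$, and we identify a measure with its density. The standard Gaussian measure is $\gamma$, and $G$ is a random vector with law $\gamma$.

\bigskip

\noindent{\bf Definition.} A {\it walk} consists of numbers $\delta,q\in(0,1)$ and a radial probability measure $\nu$ with finite second moment. Its kernel $K$ is the law of $\sum_{j\ge0}q^j(\delta G_j+Y_j)$, where all the vectors are independent, $G_j$ has law $\gamma$, and $Y_j$ has law $\nu$. Thus
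$$
K=\gamma_\delta*K',\qquad\text{where}\quad K':=\nu*K_q .
$$
The walk is {\it adapted to $w$ with constants $A,L$} if for all $r>0$

1) $(w*K_r)(\sigma*K_r)^{p-1}\le A$ everywhere,

2) $\log(w*K'_r)$ and $\log(\sigma*K'_r)$ are Lipschitz with constant $L/(\delta r)$.

\bigskip

The derivatives of $f*K_r$ will play the part of Haar coefficients. For integers $m,m'\ge1$ we put
$$
\cB_{m,m'}(f,g):=\int_0^\infty\!\!\int_{\R^n}r^{m+m'}\,|\nabla^m(f*K_r)|\,|\nabla^{m'}(g*K_r)|\,dx\,\frac{dr}r .
$$
An operator whose bilinear form is bounded by $\cB_{m,m'}$ is our substitute for a dyadic shift.

\begin{thm}\label{shift}
Let the walk be adapted to $w$ with constants $A,L$. Let $f,g$ be bounded compactly supported functions with values in finite-dimensional Hilbert spaces. Then
$$
\cB_{m,m'}(f,g)\le \Big(\frac C\delta\Big)^{m+m'}\sqrt{m!\,m'!}\;\log\frac1q\;e^{CL^2}A^{p_*}\,\|f\|_{L^p(w)}\|g\|_{L^{p'}(\sigma)},
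$$
where $C$ depends only on $p$.
\end{thm}

\noindent{\bf Remark.} The Riesz transforms are shifts in this sense for {\it every} walk, because they commute with dilations and $K$ is radial. So we may choose the walk after seeing the weight.

\section{The main point: a walk adapted to the weight}\label{geom}

H\"older's inequality gives, for a ball $B$ and a measurable $E\subset B$,
\begin{equation}\label{Ap}
w(B)\le Q\,(|B|/|E|)^p\,w(E).
\end{equation}
Since $[\sigma]_{A_{p'}}=Q^{1/(p-1)}$, whatever we deduce for $w$ from \eqref{Ap} holds for $\sigma$ too, with other constants $C$.

Fix a unit vector $\theta$ and put $\zeta(z):=\sqrt n\,|z\cdot\theta|/|z|$. This function is of size $1$ on most of a ball centered at the origin. We first show that $w$ cannot put most of its mass where $\zeta$ is much larger.

\begin{lm}\label{cone}
If $h\ge0$ is radial and nonincreasing, and $v$ is $w$ or $\sigma$, then
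$$
v*(\zeta h)\le C\sqrt\ell\;\,v*h .
$$
\end{lm}

\begin{proof}
We use an elementary estimate of volumes.

\medskip

\noindent{\bf Sublemma.} Let $n\ge4$ and $0\le a\le1/4$. The slab $\{a\le z_1\le a+1/(2\sqrt n)\}$ contains at least the fraction $c\,e^{-2na^2}$ of the unit ball.

\medskip

Indeed, the first coordinate of a random point of the unit ball has density $c_n(1-s^2)^{(n-1)/2}$. This is at most $c_ne^{-(n-1)s^2/2}$, so $c_n\ge c\sqrt n$. For $|s|\le1/2$ it is at least $c_ne^{-ns^2}$. Integration over the slab gives the Sublemma.

The function $h$ is a mixture of indicators of balls centered at the origin, and $Q$ is invariant under translations and dilations. Also $\zeta\le\sqrt n$. So it is enough to prove, for the unit ball $B$, that
\begin{equation}\label{zeta}
\int_B\zeta\,w\le C\sqrt{\log(eQ)}\;w(B).
\end{equation}
Let $\Gamma_\al:=\{z\in B: z\cdot\theta\ge\al|z|\}$, and suppose first that $1/\sqrt n\le\al\le1/2$. Put $\rho=\sqrt{1-\al^2}$. For a unit vector $\eta$ let $B_\eta$ be the closed ball with center $\al\eta$ and radius $\rho$. If $z\in\Gamma_\al$ and $s=|z|$, then
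$$
|z-\al\theta|^2\le s^2-2\al^2s+\al^2\le\max\{\al^2,1-\al^2\}=\rho^2 .
$$
Thus $\Gamma_\al\subset B_\theta$.

Move $B_\theta$ to $B_\eta$ along a segment in $N=\lceil128p\rceil$ equal steps. Consecutive centers are at distance $2a\rho$ with $a\le2\al/N$. The intersection of two consecutive balls contains the part of the first one that lies beyond the bisector. By the Sublemma and \eqref{Ap}, the $w$-measure of each ball is at most $CQe^{2pna^2}$ times that of the next. Therefore
$$
w(\Gamma_\al)\le (CQ)^Ne^{n\al^2/16}\,w(B_\eta).
$$
Now consider the points $\al\eta+u$ with $|u|\le\rho$ and $-\rho/(2\sqrt n)\le u\cdot\eta\le0$. They fill at least a fraction $c$ of $B_\eta$, and they lie in $E_\eta:=\{|z|\le1,\ z\cdot\eta\ge\al/2\}$. So $w(B_\eta)\le CQ\,w(E_\eta)$. We average over $\eta$ in the sphere. By the standard estimate of spherical caps, a given point belongs to $E_\eta$ with probability at most $e^{-n\al^2/8}$. Hence
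$$
w(\Gamma_\al)\le(CQ)^{N+1}e^{-n\al^2/16}\,w(B).
$$
For $\al>1/2$ we use $\Gamma_\al\subset\Gamma_{1/2}$, and for $n\al^2\le4$ we use $\Gamma_\al\subset B$. The same applies to $-\theta$. We get
$$
w(B\cap\{\zeta>s\})\le\min\{1,(eQ)^Ce^{-s^2/64}\}\,w(B),\qquad s>0,
$$
and \eqref{zeta} follows by integration in $s$.
\end{proof}

Next we soften the boundary of the ball of radius $\sqrt n$. Let $b=2\max\{p,p'\}$. For $u\ge0$ let $B_u$ be the ball of radius $\sqrt n+u/\sqrt n$ centered at the origin, so that $|B_u|\le e^u|B_0|$. Define the probability density
$$
k(z):=c_*\min\big\{1,\,e^{-b\sqrt n(|z|-\sqrt n)}\big\}=c_*\int_0^\infty be^{-bu}\chi_{B_u}(z)\,du .
$$
It is radial and log-concave, and $c_*\le1/|B_0|$. A vector $Y$ with density $k$ is uniformly distributed in $B_u$, where $u$ is random with density at most $be^{-(b-1)u}$. Consequently
\begin{equation}\label{Y}
\E|Y|^2\le Cn,\qquad \E\big||Y|-\sqrt n\big|\le C .
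\end{equation}

\begin{lm}\label{soft}
For every $r>0$ we have $(w*k_r)(\sigma*k_r)^{p-1}\le2^pQ$. The functions $\log(w*k_r)$ and $\log(\sigma*k_r)$ are Lipschitz with constant $C\sqrt\ell/r$.
\end{lm}

\begin{proof}
We may take $r=1$ and check the first claim at the origin. For $u,u'\ge0$ the $A_p$ condition for the larger of the two balls gives
$$
w(B_u)\,\sigma(B_{u'})^{p-1}\le Qe^{p\max\{u,u'\}}|B_0|^p\le Qe^{bu/2}e^{(p-1)bu'/2}|B_0|^p .
$$
So, with $v^\sharp:=\sup_ue^{-bu/2}v(B_u)/|B_0|$, we have $w^\sharp(\sigma^\sharp)^{p-1}\le Q$. The integral formula for $k$ gives $(v*k)(0)\le2v^\sharp$, and the first claim follows.

The function $\log k$ is Lipschitz and $|\partial_\theta k|\le b\,\zeta k$ almost everywhere. By Lemma \ref{cone}, $|\partial_\theta(v*k)|\le C\sqrt\ell\;v*k$ for every unit vector $\theta$. This is the second claim.
\end{proof}

We recall the facts on concentration that we need. If $\varphi$ is Lipschitz with constant $\Lambda$, then (see \cite{Led})
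\begin{equation}\label{gauss}
\E e^{\varphi(G)}\le\exp\big(\Lambda^2/2+\E\varphi(G)\big).
\end{equation}
For a probability measure $\mu$ let $P(\mu)$ be the best constant in the Poincar\'e inequality $\operatorname{Var}_\mu\varphi\le P(\mu)\int|\nabla\varphi|^2d\mu$. We have $P(\gamma)=1$ and $P(\mu_r)=r^2P(\mu)$. By tensorization, $P$ is subadditive under convolution, and this passes to convergent infinite convolutions. Bobkov \cite{Bob1}, \cite{Bob2} proved that $P(\mu)\le Cn^{-1}\int|z|^2d\mu$ for every radial log-concave $\mu$, with an absolute $C$. Hence $P(k)\le C$ by \eqref{Y}. Finally, by \cite{BL}, for $\varphi$ as above
\begin{equation}\label{poin}
\int e^\varphi d\mu\le3\exp\int\varphi\,d\mu\qquad\text{whenever}\quad P(\mu)\Lambda^2\le1 .
\end{equation}

\begin{lm}\label{walk}
There is $c_0=c_0(p)\in(0,1/2]$ such that the walk with $\nu=k$ and $\delta=q=c_0/\sqrt\ell$ is adapted to $w$ with constants $A=CQ$, $L=1$.
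\end{lm}

\begin{proof}
Take $r=1$. If $\log F$ is Lipschitz, then so is $\log(F*\mu)$, with the same constant, for any probability measure $\mu$ that makes the convolution finite. As $K'=k*K_q$, property 2) follows from Lemma \ref{soft} when $c_0$ is small; finiteness follows from \eqref{poin} as below.

For 1) write $K=k*\mu$ with $\mu=\gamma_\delta*K_q$. Since $P(K)\le\sum_jq^{2j}(\delta^2+P(k))\le C$, we have $P(\mu)\le\delta^2+Cq^2\le Cc_0^2/\ell$. If $c_0$ is small, Lemma \ref{soft} and \eqref{poin} give
$$
v*K\le3\exp\big(\mu*\log(v*k)\big),\qquad v=w,\sigma .
$$
Therefore
$$
(w*K)(\sigma*K)^{p-1}\le3^p\exp\Big(\mu*\log\big[(w*k)(\sigma*k)^{p-1}\big]\Big)\le6^pQ .\qedhere
$$
\end{proof}

For the maximal function we also need the {\it Gaussian walk}, in which $\nu$ is the unit mass at the origin and $\delta=q=2^{-1/2}$. Here $K=\gamma$ and $K'=\gamma_\delta$. A crude estimate will be enough for it.

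\begin{lm}\label{heat}
If $n\ge\log(eQ)$, the Gaussian walk is adapted to $w$ with constants $A=(eQ)^C$, $L=C\sqrt\ell$.
\end{lm}

\begin{proof}
We have $|\partial_\theta\gamma|\le\zeta h$, where $h(z)=\max\{1,|z|/\sqrt n\}\gamma(z)$ is radial and nonincreasing. By Lemma \ref{cone} and scaling, property 2) will follow from $w*h\le C\,w*\gamma$, which we check at the origin. Since $Q\le e^n$, inequality \eqref{Ap} gives $w(tB_0)\le(et^p)^nw(B_0)$ for $t\ge1$. Also $(w*\gamma)(0)\ge(2\pi e)^{-n/2}w(B_0)$. So the annulus $j\sqrt n\le|z|<(j+1)\sqrt n$ contributes to $(w*h)(0)$ at most
$$
(j+1)\big[e^{3/2-j^2/2}(j+1)^p\big]^n(w*\gamma)(0).
$$
The bracket is at most $4^{-j}$ for $j\ge j_0(p)$, and $h\le j_0\gamma$ for $|z|<j_0\sqrt n$. The weight $\sigma$ is treated in the same way. This proves 2).

By scaling, it is enough to prove 1) for $\gamma_{\sqrt2}=\gamma*\gamma$. Let $v=w$ or $\sigma$, and let $\varphi=\log(v*\gamma)$, which is Lipschitz with constant $C\sqrt\ell$. Couple $G$ with a vector $Y$ of density $k$ so that the two have the same direction. Then $\E|G-Y|\le C$, by \eqref{Y} and because $\E||G|-\sqrt n|\le\sqrt2$. We use \eqref{gauss}, this coupling, Jensen's inequality, and then \eqref{gauss} again with Lemma \ref{soft}:
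\begin{align*}
(v*\gamma*\gamma)(x)&\le e^{C\ell}\exp\E\varphi(x+G)\le e^{C\ell}\exp\E\varphi(x+Y)\\
&\le e^{C\ell}(v*k*\gamma)(x)\le e^{C\ell}\exp\E\log(v*k)(x+G).
\end{align*}
Multiply the inequality for $w$ by the $(p-1)$-st power of the one for $\sigma$. By Lemma \ref{soft} the result is at most $2^pe^{C\ell}Q\le(eQ)^C$.
\end{proof}

\section{The bilinear embedding and the Riesz transforms}\label{bilin}

We prove Theorem \ref{shift}. Fix $r_0>0$ and put $r_j=r_0q^j$. It is enough to show, uniformly in $r_0$, that
\begin{multline}\label{discr}
\sum_{j\ge0}\int r_j^{m+m'}|\nabla^m(f*K_{r_j})|\,|\nabla^{m'}(g*K_{r_j})|\,dx\\
\le\Big(\frac C\delta\Big)^{m+m'}\sqrt{m!\,m'!}\,e^{CL^2}A^{p_*}\|f\|_{L^p(w)}\|g\|_{L^{p'}(\sigma)}.
\end{multline}
Indeed, we can then take $r_0=rq^{-N}$, let $N\to\infty$, and integrate over $q<r\le1$ against $dr/r$. We may assume that neither $f$ nor $g$ vanishes almost everywhere.

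Let $X_0$ be distributed according to Lebesgue measure, independently of the vectors $G_j,Y_j$. Put
$$
X_{j+1/2}=X_j+\delta r_jG_j,\qquad X_{j+1}=X_{j+1/2}+r_jY_j,\qquad X_\infty=\lim_j X_j .
$$
The underlying measure $\bP$, with integral $\E$, is infinite. But it is a probability measure once $X_0$ is fixed, so conditional expectations have their usual properties. Every $X_j$, including $X_\infty$, has Lebesgue distribution. Let $\cF_j$, $j=0,\frac12,1,\dots$, be the natural filtration, and let $\E_j$ be the conditional expectation with respect to $\cF_j$. We identify a function $h$ on $\R^n$ with $h(X_\infty)$ and write $\av h_j:=\E_jh$. For integer $j$,
$$
\av h_j=(h*K_{r_j})(X_j),\qquad \av h_{j+1/2}=(h*K'_{r_j})(X_{j+1/2}).
$$
Property 1) says that $\av w_j\av\sigma_j^{p-1}\le A$ for integer $j$. Property 2), with \eqref{gauss} and Jensen's inequality, gives
\begin{equation}\label{mom}
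\E_j\av v_{j+1/2}^a\le e^{a^2L^2/2}\av v_j^a,\qquad a>0,\quad v=w,\sigma .
\end{equation}

Fix exponents, depending only on $p$, such that
$$
1<t_0<t<\min\{p,p'\},\qquad \frac1s=\frac12+\frac1{2t_0}.
$$
Then $1<s<2$. For integer $j$ put
$$
O_j(f):=\big(\E_j|\av f_{j+1/2}-\av f_j|^s\big)^{1/s}.
$$

\begin{lm}\label{herm}
We have $r_j^m|\nabla^m(f*K_{r_j})(X_j)|\le(C/\delta)^m\sqrt{m!}\;O_j(f)$.
\end{lm}

\begin{proof}
Let $F(y)=(f*K'_{r_j})(X_j+\delta r_jy)-\av f_j$. Then $\|F\|_{L^s(\gamma)}=O_j(f)$ and
$$
(\delta r_j)^m\nabla^m(f*K_{r_j})(X_j)=\nabla^m(F*\gamma)(0).
$$
The component of degree $m$ in the Hermite expansion of $F$ has $L^2(\gamma)$ norm $|\nabla^m(F*\gamma)(0)|/\sqrt{m!}$. Nelson's theorem \cite{Nel} says that the Ornstein--Uhlenbeck operator which multiplies this component by $(s-1)^{m/2}$, for every $m$, is a contraction from $L^s(\gamma)$ to $L^2(\gamma)$. Its kernel is positive, so this remains true for Hilbert space valued functions. The lemma follows.
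\end{proof}

Thus \eqref{discr} is reduced to
\begin{equation}\label{goal}
\E\sum_{j\ge0}O_j(f)\,O_j(g)\le Ce^{CL^2}A^{p_*}\|f\|_{L^p(w)}\|g\|_{L^{p'}(\sigma)}.
\end{equation}
Write $f=\phi\sigma$ and $g=\psi w$. Then $\|f\|_{L^p(w)}=\|\phi\|_{L^p(\sigma)}$ and $\|g\|_{L^{p'}(\sigma)}=\|\psi\|_{L^{p'}(w)}$. Since $s>1$, the averages of $|f|$ do not control $O_j(f)$. We use instead the larger quantities
$$
Z_j:=\av\sigma_j^{1/t'}\av{|\phi|^t\sigma}_j^{1/t},\qquad
\wt Z_j:=\av w_j^{1/t'}\av{|\psi|^tw}_j^{1/t},\qquad j=0,\tfrac12,1,\dots .
$$
They are finite and positive. By H\"older's inequality they are supermartingales, and $\av{|f|}_j\le Z_j$, $\av{|g|}_j\le\wt Z_j$. H\"older's inequality and \eqref{mom} with $a=(t_0/t')(1-t_0/t)^{-1}$ also give, for integer $j$,
\begin{equation}\label{jump}
\E_jZ_{j+1/2}^{t_0}\le\big(\E_j\av\sigma_{j+1/2}^a\big)^{1-t_0/t}\av{|\phi|^t\sigma}_j^{t_0/t}\le e^{CL^2}Z_j^{t_0}.
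\end{equation}
The same holds for $\wt Z$.

Now we introduce stopping times. Let $\tau_0=0$, and let $\tau_{i+1}$ be the first integer $j>\tau_i$ for which $Z_j>4Z_{\tau_i}$ or $\wt Z_j>4\wt Z_{\tau_i}$ (and $\infty$ if there is none). The sets $E_i:=\{\tau_i<\infty,\ \tau_{i+1}=\infty\}$ are disjoint. By the maximal inequality for positive supermartingales,
\begin{equation}\label{sparse}
\E_{\tau_i}\chi_{E_i}\ge\tfrac12\qquad\text{on }\{\tau_i<\infty\}.
\end{equation}

\begin{lm}\label{local}
On $\{\tau_i<\infty\}$ we have
$$
\E_{\tau_i}\sum_{\tau_i\le j<\tau_{i+1}}O_j(f)^2\le Ce^{CL^2}Z_{\tau_i}^2 ,
$$
and similarly for $g$ and $\wt Z$.
\end{lm}

\begin{proof}
We work conditionally on $\cF_{\tau_i}$ and put $\lambda=Z_{\tau_i}$. Consider the convex function $\Phi(x)=\lambda\sqrt{\lambda^2+|x|^2}$. Its Hessian is at least $c\,I$ for $|x|\le5\lambda$. So for $|x|\le4\lambda$,
$$
\Phi(x+h)-\Phi(x)-\Phi'(x)h\ge c\min\{|h|^2,\lambda|h|\}.
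$$
For $|h|\le\lambda$ this is Taylor's formula, and for $|h|>\lambda$ it then follows by convexity along the ray.

After time $\tau_i$ the process $\Phi(\av f_j)$ is a positive submartingale whose expectation never exceeds $\lambda(\lambda+\av{|f|}_{\tau_i})\le2\lambda^2$. For integer $j$ with $\tau_i\le j<\tau_{i+1}$ we have $|\av f_j|\le Z_j\le4\lambda$. Put $h_j=\av f_{j+1/2}-\av f_j$. We add up the expected increments of the submartingale over these half-steps and drop the others, which are nonnegative. This gives
\begin{equation}\label{bell}
\E_{\tau_i}\sum_{\tau_i\le j<\tau_{i+1}}\E_j\min\{|h_j|^2,\lambda|h_j|\}\le C\lambda^2 .
\end{equation}
For such $j$, let $\|\cdot\|_a$ denote the $L^a$ norm conditional on $\cF_j$. By \eqref{jump}, $\|h_j\|_{t_0}\le Ce^{CL^2}\lambda$. Let $h_j'=h_j\chi_{\{|h_j|\le\lambda\}}$ and $h_j''=h_j-h_j'$. By the choice of $s$,
$$
O_j(f)^2\le2\|h_j'\|_2^2+2\|h_j''\|_1\|h_j''\|_{t_0}\le Ce^{CL^2}\,\E_j\min\{|h_j|^2,\lambda|h_j|\}.
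$$
It remains to apply \eqref{bell}.
\end{proof}

Write $Z_j=\av\sigma_j\phi_j$ and $\wt Z_j=\av w_j\psi_j$. Then $\phi_j^t$ is the conditional expectation of $|\phi|^t$ with respect to the measure $\sigma\,d\bP$, and $\psi_j^t$ is that of $|\psi|^t$ with respect to $w\,d\bP$. Since $t<\min\{p,p'\}$, Doob's inequality for these two measures gives
\begin{equation}\label{doob}
\E\,\sigma\sup_j\phi_j^p\le C\|\phi\|_{L^p(\sigma)}^p,\qquad
\E\,w\sup_j\psi_j^{p'}\le C\|\psi\|_{L^{p'}(w)}^{p'}.
\end{equation}
By Lemma \ref{local} and the conditional Cauchy inequality, the left side of \eqref{goal} is at most
\begin{equation}\label{form}
Ce^{CL^2}\sum_i\E\,\chi_{\{\tau_i<\infty\}}\av\sigma_{\tau_i}\av w_{\tau_i}\,\phi_{\tau_i}\psi_{\tau_i}.
\end{equation}

We estimate this sum as in \cite{CMP}, \cite{Mo}. On $\{\tau_i<\infty\}$ put $\sigma^{(i)}=\E_{\tau_i}(\sigma\chi_{E_i})$ and $w^{(i)}=\E_{\tau_i}(w\chi_{E_i})$. Since $w^{1/p}\sigma^{1/p'}=1$, inequality \eqref{sparse} implies $2(w^{(i)})^{1/p}(\sigma^{(i)})^{1/p'}\ge1$. Let $p\ge2$. We use 1), then $\sigma^{(i)}\le\av\sigma_{\tau_i}$, and then multiply by the $(p-1)$-st power of the last inequality:
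$$
\av\sigma_{\tau_i}\av w_{\tau_i}\le A\av\sigma_{\tau_i}^{2-p}\le A(\sigma^{(i)})^{2-p}\le2^{p-1}A\,(\sigma^{(i)})^{1/p}(w^{(i)})^{1/p'}.
$$
For $p<2$ we exchange the roles of the two weights and get the same bound with $2^{p'-1}A^{1/(p-1)}$ in place of $2^{p-1}A$. By H\"older's inequality, the sum in \eqref{form} is therefore at most
$$
CA^{p_*}\Big(\sum_i\E\,\phi_{\tau_i}^p\sigma\chi_{E_i}\Big)^{1/p}\Big(\sum_i\E\,\psi_{\tau_i}^{p'}w\chi_{E_i}\Big)^{1/p'}.
$$
The sets $E_i$ are disjoint, so \eqref{doob} gives \eqref{goal}. Theorem \ref{shift} is proved.

\bigskip

Now we prove \eqref{mainR}. Take the walk of Lemma \ref{walk}. The Fourier transform of $K$ is real and radial, and we write it as $\widehat K(|\xi|)$. By \eqref{Y},
\begin{equation}\label{K2}
\int|z|^2dK(z)\le Cn .
\end{equation}
Each coordinate thus has variance at most $C$, and $\widehat K(u)\ge1-Cu^2$. Consequently
$$
c_K:=\int_0^\infty u^{d+2}\widehat K(u)^2\,\frac{du}u\ge c .
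$$
This integral is finite because of the factor $\gamma_\delta$ in $K$. Let $f$ and $g=(g_I)$, $I\in\{1,\dots,n\}^d$, be bounded and compactly supported. Plancherel's theorem gives
$$
c_K\,(R^{(d)}f,g)=\int_0^\infty\!\!\int r^{d+2}\sum_{i,I}\partial_i\partial_I(f*K_r)\,\overline{\partial_i(g_I*K_r)}\,dx\,\frac{dr}r .
$$
Hence $|(R^{(d)}f,g)|\le C\,\cB_{d+1,1}(f,g)$. We apply Theorem \ref{shift} with $\delta=q=c_0/\sqrt\ell$, $A=CQ$, $L=1$, and obtain \eqref{mainR} by duality and density.

\section{The maximal function}

By density and Fatou's lemma it is enough to prove \eqref{mainM} for $0\le f\in C_0^\infty$. Let $S_x(u)$ be the mean of $f$ over the sphere with center $x$ and radius $e^u$. We first treat the maximal function over thick annuli,
$$
\cN f(x):=\sup_{a\in\R}\int_a^{a+1}S_x(u)\,du .
$$
If a random vector $V$ has a radial density $\mu$, then $(f*\mu_{e^u})(x)=\E S_x(u+\log|V|)$. In particular,
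\begin{equation}\label{window}
\int_a^{a+1}(f*\mu_{e^u})(x)\,du\le\cN f(x),\qquad a\in\R .
\end{equation}

\begin{lm}\label{thick}
We have $\|\cN f\|_{L^p(w)}\le C\log(e\ell)\,Q^{1/(p-1)}\|f\|_{L^p(w)}$.
\end{lm}

\begin{proof}
We use the walk of Lemma \ref{walk} and the notation of Section \ref{bilin}, with integer $j$. The first step is Lerner's proof \cite{Ler} of Buckley's theorem. Let $\phi^*=\sup_j\av f_j/\av\sigma_j$. By 1),
$$
\av f_j^{p-1}\le A\,\E_j\big[(\phi^*)^{p-1}\big]/\av w_j .
$$
The right side is $A$ times the conditional expectation of $(\phi^*)^{p-1}/w$ with respect to $w\,d\bP$. We apply Doob's inequality in $L^{p'}(w\,d\bP)$, and then in $L^p(\sigma\,d\bP)$:
$$
\E\,w\sup_j\av f_j^p\le CA^{p'}\,\E\,\sigma(\phi^*)^p\le CA^{p'}\|f\|_{L^p(w)}^p .
$$
Let $H=K*K$. The conditional expectation of $\av f_j$ given $X_\infty$ is $(f*H_{r_j})(X_\infty)$. So Jensen's inequality, and the passage $r_0=rq^{-N}\to\infty$, give
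\begin{equation}\label{lac}
\Big\|\sup_{j\in\mathbb Z}f*H_{rq^j}\Big\|_{L^p(w)}\le CQ^{1/(p-1)}\|f\|_{L^p(w)},\qquad r>0 .
\end{equation}

Let $V$ have density $H$. Since $H\le c_*\le1/|B_0|$, the probability of $|V|\le\sqrt n/2$ is at most $2^{-n}\le1/2$. By \eqref{K2}, we have $\sqrt n/2\le|V|\le C\sqrt n$ with probability at least $1/4$. Hence for every $a$ there is an interval $J$ of length at most $C$ such that
$$
\int_a^{a+1}S_x(u)\,du\le4\int_J(f*H_{e^u})(x)\,du\le C\int_{\log q}^0\sup_{j\in\mathbb Z}(f*H_{e^uq^j})(x)\,du .
$$
In the last step we used $q\le1/2$. The lemma follows from \eqref{lac} and Minkowski's inequality.
\end{proof}

The average of $f$ over the ball with center $x$ and radius $e^a$ equals $\int_{-\infty}^ane^{n(u-a)}S_x(u)\,du$. Therefore $Mf\le Cn\,\cN f$, which proves \eqref{mainM} when $n\le\log(eQ)$. From now on $n\ge\log(eQ)=\ell$, and we have to replace the factor $n$ by $\ell$. We do this with the help of the imaginary powers of the Laplacian. A large power of $Q$ is harmless in their estimate, but the exponential gain is essential.

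\begin{lm}\label{imag}
There is $\kappa=\kappa(p)\in(0,1)$ such that for real $\beta$ with $|\beta|\ge1/\kappa$,
$$
|\Gamma(-i\beta)|\;\|(-\Delta)^{i\beta}f\|_{L^p(w)}\le(eQ)^Ce^{-\kappa|\beta|}\,\|f\|_{L^p(w)} .
$$
\end{lm}

\begin{proof}
For $m\ge1$ and bounded compactly supported $g$, Plancherel's theorem gives
$$
\tfrac12\Gamma(m-i\beta)\,\big((-\Delta)^{i\beta}f,g\big)=\int_0^\infty r^{2m-2i\beta}\big(\nabla^m(f*\gamma_r),\nabla^m(g*\gamma_r)\big)\,\frac{dr}r .
$$
By Theorem \ref{shift} and Lemma \ref{heat}, the right side is at most $(eQ)^CC_1^m\,m!\,\|f\|_{L^p(w)}\|g\|_{L^{p'}(\sigma)}$ in absolute value, where $C_1=C_1(p)\ge1$. Also $|\Gamma(m-i\beta)|\ge|\beta|^m|\Gamma(-i\beta)|$. Take $\kappa=1/(eC_1)$ and $m=\lfloor\kappa|\beta|\rfloor$. Then $C_1^mm!/|\beta|^m\le e^{-m}\le e^{1-\kappa|\beta|}$.
\end{proof}

Next we majorize a thin shell by a combination of Gaussians with almost real variance. Let $\eps=\kappa/8$ and
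$$
W(z):=\sqrt n\,\gamma(z)\,F(|z|^2-n),\qquad
F(h):=\Big(\frac{\sin\eps h}{\eps h}\Big)^2=\frac1{2\eps}\int_{-2\eps}^{2\eps}\Big(1-\frac{|y|}{2\eps}\Big)e^{iyh}\,dy .
$$

\begin{lm}\label{major}
We have $Mf\le C\sup_rf*W_r$ and $\int W\le C$. Moreover,
$$
\widehat W(\xi)=\int_{-2\eps}^{2\eps}e^{-\omega_y|\xi|^2}\,d\Pi(y),\qquad\omega_y=\frac1{2(1-2iy)},
$$
where $\Pi$ is a complex measure of total variation at most $C$.
\end{lm}

\begin{proof}
By Stirling's formula, $|B_0|\ge c\,(2\pi e)^{n/2}/\sqrt n$. So $W\ge c/|B_0|$ on the shell $n-1\le|z|^2\le n$, whose volume is at least $(1-e^{-1/2})|B_0|$. Thus the average of $f(x-\cdot)$ over this shell is at most $C(f*W)(x)$. Up to a null set, a ball is a disjoint union of dilates of the shell. This gives the first claim.

The Fourier transform of $\gamma(z)e^{iy|z|^2}$ is $(1-2iy)^{-n/2}e^{-\omega_y|\xi|^2}$. So the formula for $\widehat W$ holds with
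$$
d\Pi(y)=\frac{\sqrt n}{2\eps}\Big(1-\frac{|y|}{2\eps}\Big)e^{-iyn}(1-2iy)^{-n/2}\,dy .
$$
For $|y|\le1/2$ we have $|1-2iy|^{-n/2}\le e^{-ny^2/2}$. Hence the total variation of $\Pi$ is at most $C/\eps$. Taking $\xi=0$ we get the bound for $\int W$.
\end{proof}

Put $\Psi_x(u):=(f*W_{e^{u/2}})(x)$, so that $Mf(x)\le C\sup_u\Psi_x(u)$. We split $\Psi_x$ into low and high frequencies in the variable $u$. Fix a Schwartz function $\rho$ on $\R$ with $0\le\widehat\rho\le1$ and $\widehat\rho=1$ on $[-1,1]$. For $T\ge1/\kappa$ let $\rho^T(u)=T\rho(Tu)$.

The low frequencies are controlled by positivity. By \eqref{window} and Lemma \ref{major}, the integral of $\Psi_x$ over any interval of length $1$ is at most $C\cN f(x)$. Hence
\begin{equation}\label{low}
\sup_u|(\Psi_x*\rho^T)(u)|\le CT\,\cN f(x).
\end{equation}

For the high frequencies let $U(u)=\exp(-\omega e^u)$ with $\omega=\omega_y$. The derivative $U'$ is a Schwartz function, and $\int U'(u)e^{-i\beta u}du=-\omega^{i\beta}\Gamma(1-i\beta)$. It follows that
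$$
U(u)-(U*\rho^T)(u)=\frac1{2\pi}\int_{|\beta|>T}\big(1-\widehat\rho(\beta/T)\big)\,\omega^{i\beta}\,\Gamma(-i\beta)\,e^{i\beta u}\,d\beta ,
$$
because the two sides have the same derivative and tend to $0$ as $u\to+\infty$. Since $|\arg\omega_y|\le4\eps$, we have $|\omega^{i\beta}|\le e^{\kappa|\beta|/2}$. Replace $u$ by $u+\log|\xi|^2$, integrate against $d\Pi(y)$, multiply by $\widehat f(\xi)$, and invert the Fourier transform in $\xi$. All the integrals converge absolutely, and we obtain
$$
\sup_u|\Psi_x(u)-(\Psi_x*\rho^T)(u)|\le C\int_{|\beta|>T}e^{\kappa|\beta|/2}\,|\Gamma(-i\beta)|\,|(-\Delta)^{i\beta}f(x)|\,d\beta .
$$
We combine this with \eqref{low} and apply Lemmas \ref{thick} and \ref{imag}:
$$
\|Mf\|_{L^p(w)}\le\Big(CT\log(e\ell)\,Q^{1/(p-1)}+(eQ)^Ce^{-\kappa T/2}\Big)\|f\|_{L^p(w)} .
$$
Take $T$ to be a large constant times $\log(eQ)=\ell$. Then the second term in the brackets is at most $1$. This proves \eqref{mainM} and completes the proof of Theorem \ref{main}.

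\end{document}
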